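\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Prob}{{\bf P}}
\newcommand{\E}{{\bf E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\dist}{{\rm dist}}
\renewcommand{\Im}{{\rm Im}\,}
\renewcommand{\Re}{{\rm Re}\,}

\begin{document}

\title{Harmonic measure and winding\\ on the two sides of SLE curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the predictions of Duplantier and Binder for the joint multifractal spectrum of harmonic measure and winding of $SLE_\kappa$, on one side of the curve and on both sides at once. The result is almost sure and holds for every $\kappa>0$. Except at the top of the spectrum, each nonempty level set has infinite Hausdorff measure in its own dimension.
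\end{abstract}

\section{Introduction}

The interfaces of critical planar lattice models are expected, and in several cases known, to converge to the Schramm-Loewner evolution $SLE_\kappa$ \cite{Sch}. The size of this curve as a whole is now well understood. For $\kappa<8$ its Hausdorff dimension is $d=1+\kappa/8$ \cite{Bf}, its Hausdorff $d$-measure is zero \cite{Rez}, and its $d$-dimensional Minkowski content exists \cite{LR}. The exact gauge function asked for in \cite{Rez} was recently found in \cite{OAI}, and Zhan \cite{Zh26} showed that the resulting measure is a multiple of the content.

A finer problem is to sort the points of the curve by the way it looks near them, and to find the size of each class. Near a given point there are three basic exponents: the decay of harmonic measure on the left, its decay on the right, and the rate at which the curve spirals. Using quantum gravity, Duplantier predicted the dimension of the set where one harmonic exponent is prescribed \cite{D00}, and where both are \cite{D03}. Duplantier and Binder \cite{DB} predicted the \emph{mixed spectrum}, in which the winding is prescribed too. Its two-sided form is in \cite{D04}.

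The first prediction was proved for $\kappa\le4$ by Gwynne, Miller and Sun \cite{GMS}, using the coupling of SLE with the Gaussian free field. This is the closest earlier work. The averaged spectrum was computed in \cite{BS}, and averages involving the winding have been studied by Binder and Duplantier and in \cite{BGR,DHNZ}. Almost sure spectra are also known for the tip of the curve \cite{JL}, for its intersection with the boundary \cite{ABV}, and, without winding, for the Brownian frontier (see \cite{LSW}). To our knowledge the almost sure mixed spectrum and the two-sided spectra have remained open. We determine them here, and we also decide the question of \cite{Rez}, the measure in the critical dimension, for the level sets.

We now give the definitions. Let $\gamma$ be chordal $SLE_\kappa$ from $0$ to $\infty$ in $\HH$, parametrized by capacity, and fix $T>0$. Let $\varphi_T$ map $\HH$ conformally onto the unbounded component $H_T$ of $\HH\setminus\gamma[0,T]$, with $\varphi_T(0)=\gamma(T)$ and $\varphi_T(z)\sim z$ at infinity. For $\alpha>0$ and $\lambda\in\R$, we say that $x\in\R$ has \emph{type} $(\alpha,\lambda)$ if
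\begin{equation}\label{type}
\lim_{y\downarrow0}\frac{\log\big(y\,\varphi_T'(x+iy)\big)}{\log y}=\frac{1+i\lambda}{\alpha},
\end{equation}
where a continuous branch of the logarithm is used. Thus the hyperbolic geodesic to $\varphi_T(x)$ is at distance about $r$ from its endpoint when $y\approx r^\alpha$, and by then it has turned through an angle of about $\lambda\log r$. The real part of \eqref{type} is the exponent studied in \cite{GMS}.

Let $n\in\{1,2\}$ be the number of sides considered, and let $P=(\alpha_1,\dots,\alpha_n,\lambda)$. Let $\Theta_T(P)$ be the set of $z\in\HH$ for which there are $x_1<0$ and, if $n=2$, $x_2>0$, such that
\[
\varphi_T(x_j)=z\quad\text{and}\quad x_j\text{ has type }(\alpha_j,\lambda),\qquad 1\le j\le n .
\]
For $\kappa>4$ these are points of the outer boundary of the hull when $n=1$, and cut points when $n=2$. Put
\[
b=\frac{(4+\kappa)^2}{8\kappa},\qquad c_1=\frac12+\frac2\kappa,\qquad c_2=1,\qquad
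\Gamma=(1+\lambda^2)\sum_{j=1}^n\frac1{2\alpha_j}.
\]
Define $f(P)=-\infty$ if $\Gamma\ge1$, and otherwise
\begin{equation}\label{spectrum}
f(P)=b-\frac{b-2}{2}\sum_{j=1}^n\alpha_j-\frac{\kappa c_n^2}{8}\,\frac{1+\lambda^2}{1-\Gamma}.
\end{equation}
For $n=1$ this is the formula of Duplantier and Binder,
\[
f(\alpha,\lambda)=\alpha+b-\frac{b\,\alpha^2}{2\alpha-1-\lambda^2}.
\]
If $\kappa\neq4$, then $f$ has exactly one critical point $P_*$, which is its maximum. If $\kappa=4$ it has none, and the condition $P\ne P_*$ below is void. We write $\mathcal H^s$ for Hausdorff $s$-measure and $\dim$ for Hausdorff dimension, with $\dim\emptyset=0$.

\begin{theorem}\label{main}
Fix $\kappa>0$, $T>0$, $n\in\{1,2\}$ and $P$. With probability one the following hold.
\begin{enumerate}
\item[(i)] If $f(P)<0$, then $\Theta_T(P)$ is empty.
\item[(ii)] If $f(P)\ge0$, then $\dim\Theta_T(P)=f(P)$.
\item[(iii)] If $f(P)\ge0$ and $P\ne P_*$, then $\mathcal H^{f(P)}(\Theta_T(P))=\infty$.
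\end{enumerate}
If $\kappa\le4$, the same is true of $\Theta_T(P)\cap\gamma[s,t]$ for all $0\le s<t\le T$.
\end{theorem}

For $\kappa<4$ we have $f(P_*)=d$, so the theorem of \cite{Rez} says that the exception in (iii) is needed: at $P_*$ the measure is zero. For $\kappa>4$, the value $f(P_*)$ is $1+2/\kappa$ when $n=1$ and $3-3\kappa/8$ when $n=2$. These are the known dimensions of the outer boundary and, for $\kappa<8$, of the set of cut points \cite{MW}. The proof uses none of these dimension results, nor \cite{GMS}.

Types can be defined in the same way for the boundary points of any Jordan domain, and we obtain the following.

\begin{corollary}\label{frontier}
For each $P$, statements (i)--(iii) with $\kappa=8/3$ hold almost surely for the outer boundary of a planar Brownian bridge from $0$ to $0$. The two sides are the two components of its complement in the sphere.
\end{corollary}

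The idea of the proof is to cut the driving function at the time $t$ when the point is drawn. The past of $t$ determines a map near the tip, and this map carries all of the winding. The future of $t$ determines how much each side is then compressed, through two Bessel processes. The two pieces are independent, and at small scales each depends only on the driving function near $t$. The two-point estimate, which is the main difficulty in \cite{GMS}, therefore reduces to the independence of Brownian increments.

The treatment of the past follows the reverse flow analysis of \cite{Law09,JL}, with a complex exponent. The treatment of the future is related to \cite{ABV}. The selection of times that are good at every scale is the second moment scheme of \cite{DPRZ}. Statement (iii) parallels a known property of Besicovitch subsets of self-similar sets \cite{MWW}.

In Theorem \ref{main}, as in \cite{GMS}, the exceptional null set depends on the parameter. We leave the following open.

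\medskip
{\bf Question:} Do (i)--(iii) hold almost surely for all $P$ at the same time?

\section{SLE and its martingales}

\subsection{The Loewner flows}

We refer to \cite{Law1} for the basic theory. The Loewner maps $g_t:H_t\to\HH$ solve $\partial_tg_t=2/(g_t-U_t)$, where $U$ is $\sqrt\kappa$ times a standard Brownian motion. We have $\varphi_t(z)=g_t^{-1}(z+U_t)$. For $s\le t$ put
\[
\varphi_{s,t}(z)=g_s(\varphi_t(z))-U_s .
\]
This map depends only on the increments of $U$ in $[s,t]$, and $\varphi_{s,u}=\varphi_{s,t}\circ\varphi_{t,u}$.

For fixed $T$, the process $Z_s=\varphi_{T-s,T}(z)$, $0\le s\le T$, is the \emph{reverse flow}
\[
dZ_s=-\frac{2}{Z_s}\,ds+\sqrt\kappa\,dB_s,\qquad Z_0=z,
\]
driven by the Brownian motion $\sqrt\kappa B_s=U_T-U_{T-s}$. Write $Y=\Im Z$ and $\theta=\arg Z$, and let $Z'$ be the derivative of $Z$ in $z$. Then
\begin{equation}\label{flow}
d\log Y=\frac{2\,ds}{|Z|^2},\qquad d\log Z'=\frac{2\,ds}{Z^2}=e^{-2i\theta}\,d\log Y,\qquad d(Y^2)=4\sin^2\theta\,ds .
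\end{equation}
The second equation fixes our branch of $\log\varphi_{s,t}'$. This branch is additive under composition.

A real point to the left ($j=1$) or right ($j=2$) of the driving function lies at a distance $V_j$ from it which follows the \emph{forward flow}
\begin{equation}\label{bessel}
dV_j=\frac{2}{V_j}\,ds-(-1)^j\,dU_s .
\end{equation}
Two positive solutions with the same $j$ stay ordered, and the distance between them does not increase.

Let $\varrho$ be the hyperbolic distance in $\HH$ for the metric $|dz|/\Im z$. By the Koebe theorems \cite{Pom}, every conformal map $\varphi:\HH\to\C$ satisfies
\begin{gather}
|\log\varphi'(z)-\log\varphi'(w)|\le C\varrho(z,w),\qquad
|\varphi(z)-\varphi(w)|\le e^{C\varrho(z,w)}\,|\varphi'(z)|\,\Im z,\label{koebe}\\
\tfrac12|\varphi'(z)|\,\Im z\le\dist(\varphi(z),\partial\varphi(\HH))\le2|\varphi'(z)|\,\Im z .\label{quarter}
\end{gather}
It follows from \eqref{quarter} that
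\begin{equation}\label{close}
|\varphi(z)-\varphi(w)|\le\tfrac1{50}\dist(\varphi(z),\partial\varphi(\HH))\quad\Longrightarrow\quad\varrho(z,w)\le\tfrac1{20}.
\end{equation}

The type of $x$ is unchanged if we follow $\varphi_T$ by a map that is conformal near $\varphi_T(x)$. By \eqref{koebe} it is also unchanged if we precede $\varphi_T$ by a map that is conformal near the corresponding real point, and is real and increasing on the real axis. We refer to these two facts as \emph{invariance of types}.

\subsection{Martingales}

The local martingales below are of the kind used in \cite{RS,SW,Law09}. We write $|w^A|=\exp\Re(A\log w)$ and
\[
p=1+\frac4\kappa,\qquad A(\rho)=\frac\kappa8\,\rho\,(2p-\rho),\qquad \chi(x)=\frac\kappa4\,x\,(2p-1-x).
\]
Note that $b=\kappa p^2/8$ and $\kappa(p-1)/4=1$. For $\rho\in\C$ and $x=\Re\rho$,
\begin{equation}\label{degree}
\Re A(\rho)-\frac\kappa8|\rho|^2=\frac\kappa4\,x(p-x)=\chi(x)-x .
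\end{equation}

\begin{proposition}\label{mart}
The following processes are local martingales.
\begin{enumerate}
\item[(a)] For $\rho\in\C$, the process $M^\rho=|(Z')^{A(\rho)}Z^\rho|\,Y^{-\kappa|\rho|^2/8}$. It satisfies $dM^\rho=\sqrt\kappa\,\Re(\rho/Z)\,M^\rho\,dB$.
\item[(b)] For real $a_1,a_2$ and the reverse flows $Z_1,Z_2$ from distinct points $z_1,z_2$,
\[
M^{a_1,a_2}=M^{a_1}(z_1)\,M^{a_2}(z_2)\,\big(|Z_1-Z_2|\,|Z_1-\overline{Z_2}|\big)^{-\kappa a_1a_2/4}.
\]
\item[(c)] For real $\beta_1,\beta_2$, with $h_j=\frac\kappa4\beta_j(\beta_j+p-2)$ and $K_j(s)=\int_0^s2V_j^{-2}$,
\[
\widehat M=(V_1+V_2)^{\kappa\beta_1\beta_2/2}\prod_je^{-h_jK_j}V_j^{\beta_j}.
\]
It satisfies $d\widehat M=(\beta_1/V_1-\beta_2/V_2)\,\widehat M\,dU$. When $n=1$ we put $\beta_2=0$ and omit $V_2$.
\end{enumerate}
\end{proposition}

\begin{proof}
It\^o's formula gives $d\log Z=-\frac{\kappa p}{2}Z^{-2}ds+\sqrt\kappa\,Z^{-1}dB$. By \eqref{flow}, the drift of $\log M^\rho$ is
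\[
-\frac\kappa4\Big(\Re\frac{\rho^2}{Z^2}+\frac{|\rho|^2}{|Z|^2}\Big)=-\frac\kappa2\Big(\Re\frac\rho Z\Big)^2,
\]
which proves (a). For (b), we have $d\log(Z_1-Z_2)=2\,ds/(Z_1Z_2)$, and likewise with $\overline{Z_2}$. So the last factor cancels the cross variation $\kappa a_1a_2\,\Re(1/Z_1)\,\Re(1/Z_2)$ of the first two. In (c), each $e^{-h_jK_j}V_j^{\beta_j}$ is a local martingale. Since $d\log(V_1+V_2)=2\,ds/(V_1V_2)$, the first factor cancels their cross variation $-\kappa\beta_1\beta_2/(V_1V_2)$.
\end{proof}

\subsection{The exponents}\label{exponents}

Fix $P$ and a number $Q>c_n$. Let $e_j>0$ be proportional to $1/\alpha_j$, with $\sum_je_j=Q-c_n$. Put
\[
\sigma=1+i\lambda,\qquad q=Q(1-i\lambda),\qquad\rho=p-q,\qquad A=A(\rho),\qquad\beta_j=e_j+1-\frac p2 .
\]
Then
\begin{equation}\label{hj}
\Re(A\sigma)=b-\frac\kappa8Q^2(1+\lambda^2),\qquad h_j=\frac\kappa4e_j^2-\frac{b-2}2 .
\end{equation}
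Define
\[
f_Q=\Re(A\sigma)+\sum_j\alpha_jh_j=b-\frac{b-2}2\sum_j\alpha_j-\frac\kappa8(1+\lambda^2)\Big[Q^2-\frac{(Q-c_n)^2}{\Gamma}\Big].
\]
If $\Gamma\ge1$, the bracket is unbounded in $Q$. If $\Gamma<1$, its maximum is $c_n^2/(1-\Gamma)$, attained at $Q=c_n/(1-\Gamma)$. In both cases
\begin{equation}\label{inf}
f(P)=\inf_{Q>c_n}f_Q .
\end{equation}

For the rest of this subsection let $\Gamma<1$ and $Q=c_n/(1-\Gamma)$. Then $Q>1/2$ and $e_j=Q(1+\lambda^2)/(2\alpha_j)$. Put
\[
\vartheta=\frac{2Q-1}{Q(1+\lambda^2)}>0,\qquad\mu_j=\alpha_j\vartheta=\frac{2Q-1}{2e_j},
\]
so that $(1-\bar q)/q=1-\vartheta\sigma$. We have $\sum_j\beta_j=Q+1-p$ for both values of $n$, and therefore
\begin{equation}\label{two}
\sum_j(h_j+\beta_j)+\frac\kappa2\beta_1\beta_2=\frac\kappa4(Q+1-p)(Q+p-2)=2-\chi(p-Q).
\end{equation}
The costs of the past and of the future will be
\[
I^-=\chi(p-Q)-\vartheta\,\Re(A\sigma),\qquad I^+=2-\chi(p-Q)-\sum_jh_j\mu_j .
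\]
They satisfy
\begin{equation}\label{cost}
2-I^--I^+=\vartheta f(P).
\end{equation}

Finally, $f$ has negative derivative in $\lambda^2$, and $\partial f/\partial\alpha_j=h_j$. So $P$ is critical exactly when $\lambda=0$ and $e_j=|2/\kappa-1/2|$ for each $j$. This determines $P_*$ for $\kappa\ne4$, and is impossible for $\kappa=4$.

\section{Proof of Theorem \ref{main}}

The upper bound is a first moment argument. For the lower bound we construct a set of times whose past and future behave in the right way at every scale. We first deduce the theorem from three lemmas, and then prove the lemmas.

\subsection{The upper bound}

\begin{lemma}\label{first}
Fix $P$, $Q>c_n$ and $\delta\in(0,1)$. There is $C$ such that the following holds for each $\epsilon\in(0,1)$ and all sufficiently large $L$. Suppose that $\Im z_j=y_j=e^{-\alpha_jL}$ and $\delta\le(-1)^j\,\Re z_j\le1/\delta$ for $j\le n$, and put $w_j=\varphi_T(z_j)$. Then the event
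\begin{equation}\label{event}
\begin{gathered}
|\log(y_j\varphi_T'(z_j))+\sigma L|\le\epsilon L\quad(j\le n),\\
\Im w_1\ge\delta,\qquad|w_1|\le1/\delta,\qquad|w_1-w_n|\le e^{-(1-\epsilon)L}
\end{gathered}
\end{equation}
has probability at most $\exp\{-L(\sum_j\alpha_j-f_Q-C\sqrt\epsilon)\}$.
\end{lemma}

Let $z\in\Theta_T(P)$, with preimages $x_j$. For an integer $L$, let $z_j$ be a point of $y_j\Z+iy_j$ closest to $x_j$. By \eqref{type} and \eqref{koebe}, $\log(y_j\varphi_T'(z_j))=-\sigma L+o(L)$. Integrating $|\varphi_T'|$ along the vertical line gives $|w_j-z|\le e^{-L+o(L)}$. Hence there is a rational $\delta$ such that, for every $\epsilon$ and all large $L$, the event \eqref{event} occurs and $|w_1-z|\le e^{-(1-\epsilon)L}$.

For given $\delta$ there are $O(e^{L\sum_j\alpha_j})$ choices of the grid points $z_j$. By Lemma \ref{first}, the expected number of choices for which \eqref{event} occurs is $O(e^{(f_Q+C\sqrt\epsilon)L})$.

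If $f(P)<0$, choose $Q$ by \eqref{inf} and then $\epsilon$ so that this exponent is negative. The Borel-Cantelli lemma gives (i). If $f(P)\ge0$, take $Q$ with $f_Q=f(P)$ and cover by the disks of radius $e^{-(1-\epsilon)L}$ about the points $w_1$. The part of $\Theta_T(P)$ that belongs to $\delta$ then has dimension at most $(f(P)+C\sqrt\epsilon)/(1-\epsilon)$ almost surely. Letting $\epsilon\downarrow0$ and taking the union over $\delta$ gives $\dim\Theta_T(P)\le f(P)$.

\subsection{The lower bound}

We first describe the behavior that we require over $N$ consecutive scales. Let $\Gamma<1$, and use the notation of the second half of Section \ref{exponents}. Put
\[
S=N^{3/4},\qquad v=e^{-N-2S},\qquad s_N=1-e^{-2N}.
\]
Let $\mathcal A_N(P)$ be the event that the reverse flow from $ie^{-N}$ satisfies, at time $s_N$,
\begin{equation}\label{A}
\varrho(Z,i)\le S,\qquad|\log Z'-(1-\vartheta\sigma)N|\le S .
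\end{equation}
Let $\mathcal B_N(P)$ be the event that the forward flows with $V_j(0)=v$, $j\le n$, satisfy, for all $s\le s_N$,
\begin{equation}\label{B}
\Big|\log\frac{V_j(s)}{v+\sqrt s}\Big|\le S,\qquad\Big|K_j(s)-(\mu_j-1)\log\Big(1+\frac{\sqrt s}{v}\Big)\Big|\le S .
\end{equation}

\begin{lemma}\label{block}
Uniformly for $P$ in a compact subset of $\{\Gamma<1\}$, and for all large $N$,
\[
\Prob[\mathcal A_N(P)]\ge e^{-I^-N-CS},\qquad\Prob[\mathcal B_N(P)]\ge e^{-I^+N-CS}.
\]
\end{lemma}

Now fix $P$ with $f(P)\ge0$. If $P=P_*$ and $f(P)=0$ there is nothing left to prove, so we exclude this case. We approach $P$ slowly from the side on which $f$ is larger, by setting
\[
P_k=P+k^{-1/8}\,\nabla f(P).
\]
A subscript $k$ on $f,\vartheta,\sigma,\mu_j$ means that they are evaluated at $P_k$. For large $k$,
\begin{equation}\label{gain}
f_k\ge ck^{-1/8},\qquad\text{and}\qquad f_k-f(P)\ge ck^{-1/8}\ \text{ if }P\ne P_* .
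\end{equation}
Put
\[
\ell_k=e^{-k^2},\qquad\tau_k=\ell_k^2,\qquad N_k=2k+1,\qquad S_k=N_k^{3/4},
\]
so that $\ell_{k+1}=\ell_ke^{-N_k}$.

Call a time $t$ \emph{$k$-good} if both of the following hold, after scaling space by $1/\ell_k$ and time by $1/\tau_k$:
\begin{itemize}
\item the event $\mathcal A_{N_k}(P_k)$ occurs for the reverse flow run from time $t-\tau_{k+1}$ down to time $t-\tau_k$;
\item the event $\mathcal B_{N_k}(P_k)$ occurs for the forward flow run from time $t+\tau_{k+1}$ up to time $t+\tau_k$.
\end{itemize}
These two events are independent. By Lemma \ref{block} and \eqref{cost}, the probability $\pi_k$ that $t$ is $k$-good satisfies
\begin{equation}\label{pik}
\pi_k\ge\exp\{-(2-\vartheta_kf_k)N_k-CS_k\}.
\end{equation}

Fix a large deterministic $k_0$. For the moment take $T=2\tau_{k_0}$, and let $I=[\tau_{k_0},\frac32\tau_{k_0}]$. Let $\T_m$ be the set of $t\in I$ that are $k$-good for $k_0\le k\le m$, and let $\T=\bigcap_m\T_m$. These sets are closed, because the flows depend continuously on the driving function. Put
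\[
\Psi_k=\sum_{k_0\le i<k}\vartheta_i\sigma_iN_i,\qquad r_k=|e^{-\Psi_k}|,\qquad\Phi_k=\sum_{k_0\le i<k}\vartheta_if_iN_i .
\]

\begin{lemma}\label{geometry}
If $k_0$ is large enough, then almost surely there are $C<\infty$ and a map $t\mapsto z(t)$ from $\T$ into $\Theta_T(P)$ with the following properties. Its range lies in a compact subset of $\HH$. For every $k\ge k_0$, the preimage of any disk of radius $r_k$ can be covered by $\exp(Ck^{7/4})$ intervals of length $\tau_k$.
\end{lemma}

We show that $\T$ is large with positive probability. Let $\nu_m$ be Lebesgue measure on $\T_m$ divided by $\prod_{k=k_0}^m\pi_k$, so that $\E[\nu_m(I)]=|I|$.

Suppose that $s<t$ and $t-s\ge2\tau_{j+1}$. Consider the past events of $s$ and the future events of $t$ for all $k$, together with the future events of $s$ and the past events of $t$ for $k>j$. They concern the increments of $U$ on intervals with disjoint interiors, so they are independent. Hence
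\begin{equation}\label{twopoint}
\frac{\Prob[s,t\in\T_m]}{\Prob[s\in\T_m]\,\Prob[t\in\T_m]}\le\prod_{k=k_0}^j\pi_k^{-1}.
\end{equation}
By \eqref{pik}, the expected $\nu_m\otimes\nu_m$-mass of $\{2\tau_{j+1}\le|s-t|<2\tau_j\}$ is at most $\exp(-\Phi_j+Cj^{7/4})$. By \eqref{gain} we have $\Phi_{j+1}-\Phi_j\ge cj^{7/8}$. So the same bound, with a larger $C$, holds for the set $\{|s-t|<2\tau_j\}$. Therefore, for a large constant $C'$, the energy
\[
\mathcal E(\nu)=\sum_{j\ge k_0}e^{\Phi_j-C'j^{7/4}}\,(\nu\otimes\nu)\{|s-t|<2\tau_j\}
\]
satisfies $\sup_m\E[\mathcal E(\nu_m)]<\infty$. Its first term controls $\nu_m(I)^2$.

By the Paley-Zygmund and Markov inequalities, there are $c,C>0$ such that the event $\{\nu_m(I)\ge c,\ \mathcal E(\nu_m)\le C\}$ has probability at least $c$ for every $m$. Let $\mathcal G$ be the event that this happens for infinitely many $m$. Then $\Prob[\mathcal G]\ge c$.

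On $\mathcal G$, a subsequence of $\nu_m$ converges weakly to a nonzero measure $\nu$ on $\T$, which has finite energy by lower semicontinuity. We restrict $\nu$ to a set of positive measure on which the potential associated with $\mathcal E$ is bounded. Then, with a random $C$,
\begin{equation}\label{frostman}
\nu(J)\le\exp(-\Phi_k+Ck^{7/4})\qquad\text{for every interval $J$ of length $\tau_k$.}
\end{equation}

Consider a disk of radius $r\in(r_{k+1},r_k]$. By Lemma \ref{geometry} and \eqref{frostman}, its preimage under $t\mapsto z(t)$ has outer $\nu$-measure at most
\[
\exp(-\Phi_k+Ck^{7/4})\le r^{f(P)}\exp\Big\{-\sum_{k_0\le i<k}\vartheta_i\big(f_i-f(P)\big)N_i+C''k^{7/4}\Big\}.
\]
If $P\ne P_*$, the sum is at least $ck^{15/8}-C$ by \eqref{gain}, so the right side is $o(r^{f(P)})$. Summing over any cover of $z(\T)$ by small disks gives $\mathcal H^{f(P)}(z(\T))=\infty$. If $P=P_*$, the sum vanishes. Since $\log(1/r)\asymp k^2$, the right side is $r^{f(P)-o(1)}$, and $\dim z(\T)\ge f(P)$. This proves the lower bounds on the event $\mathcal G$, for the horizon $T=2\tau_{k_0}$.

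Now let $T'>0$ be arbitrary. For small $\delta>0$, let $\mathcal G_\delta$ be the event $\mathcal G$ for the driving function
\[
u\mapsto\delta^{-1/2}\big(U_{T'+\delta(u-T)}-U_{T'-\delta T}\big).
\]
On $\mathcal G_\delta$ the lower bounds hold for the map $\varphi_{T'-\delta T,T'}$, on a set that lies in a compact subset of $\HH$. The map $\varphi_{T'-\delta T}$ is bi-Lipschitz on that subset. By invariance of types, the lower bounds hold for $\varphi_{T'}$.

The event $\limsup_m\mathcal G_{1/m}$ has probability at least $\Prob[\mathcal G]>0$. It belongs to the germ $\sigma$-field of the increments of $U$ on the two sides of $T'$, so it has probability one by Blumenthal's law. This proves (ii) and (iii).

Finally let $\kappa\le4$, so that $\gamma$ is simple and stays in $\HH$ after time $0$ \cite{RS}. Apply the result to $\varphi_{s,t}$ for all rational $s<t\le T$. The map $\varphi_{t,T}^{-1}$ extends conformally across $\R\setminus\{0\}$ and preserves signs there. By invariance of types, the lower bounds hold for $\Theta_T(P)\cap\gamma[s,t]$. This completes the proof of Theorem \ref{main}, given the lemmas.

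\subsection{Proofs of the lemmas}

\begin{proof}[Proof of Lemma \ref{first}]
Run the reverse flows $Z_j$ from $z_j$, so that $Z_j(T)=w_j$. We use the fact that a positive local martingale increases by a factor $x$ with probability at most $1/x$. By \eqref{hj},
\begin{equation}\label{oneminus}
\frac\kappa4\,x(p-x)=1-h_j\qquad\text{for }x=\frac p2\pm e_j .
\end{equation}

Suppose that $n=1$. Then $\Re\rho=p-Q=p/2-e_1$. On the event \eqref{event} we have $\log Z_1'(T)=(\alpha_1-\sigma)L+O(\epsilon L)$. So \eqref{degree} and \eqref{oneminus} give
\[
\log\frac{M^\rho_T}{M^\rho_0}=L\big[\alpha_1(1-h_1)-\Re(A\sigma)\big]+O(\epsilon L)=L(\alpha_1-f_Q)+O(\epsilon L),
\]
as required.

Suppose that $n=2$. We use one martingale until the two points have come together, and another after that. Let $\tau$ be the first time $s\le T$ at which
\begin{equation}\label{stop}
|Z_1|\le LY_1,\qquad|Z_1-Z_2|\le\frac{Y_1}{10},\qquad\Big|\log\frac{y_jZ_j'}{Y_1}\Big|\le C_0\sqrt\epsilon\,L\quad(j=1,2).
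\end{equation}
We claim that, for a suitable $C_0$, such a time exists on the event \eqref{event}. Put
\[
\Upsilon_j(s)=Y_j(s)\,|Z_j'(T)/Z_j'(s)|=Y_j(s)\,|\varphi_{T-s}'(Z_j(s))| .
\]
By \eqref{quarter}, this is within a factor $2$ of $\dist(w_j,\partial H_{T-s})$. By \eqref{flow},
\[
d\log\Upsilon_j=2\sin^2\theta_j\,d\log Y_j .
\]
Put $r=e^{-(1-\epsilon)L}$. On \eqref{event} we have $e^{-2\epsilon L}r\le\Upsilon_j(0)\le r$ and $\Upsilon_1(T)\ge\delta$, and the total increase of $\log Y_j$ is at most $CL$. Hence, while $\Upsilon_1$ rises from $100r$ to $200r$, there is a time $s$ at which $\sin^2\theta_1\ge c/L$. The first condition in \eqref{stop} holds at this time.

Also $|w_1-w_2|\le r\le\dist(w_1,\partial H_{T-s})/50$. So \eqref{close} gives the second condition, and shows that $Y_2(s)\asymp Y_1(s)$ and $\Upsilon_2(s)\asymp r$. Consequently
\[
0\le\log\frac{Y_j(s)}{y_j|Z_j'(s)|}=\log\frac{\Upsilon_j(s)}{\Upsilon_j(0)}=\int_0^s2\sin^2\theta_j\,d\log Y_j\le2\epsilon L+C .
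\]
By \eqref{flow} and the Cauchy-Schwarz inequality,
\[
|\arg Z_j'(s)|\le\int_0^s2\sin\theta_j\,d\log Y_j\le C\sqrt\epsilon\,L .
\]
This gives the third condition and proves the claim.

Let $a_j=p/2+e_j>0$. Consider the positive local martingale that equals $M^{a_1,a_2}$ up to time $\tau$, and afterwards equals $M^{a_1,a_2}_\tau M^\rho_s(z_1)/M^\rho_\tau(z_1)$. Write $R=Y_1(\tau)$. We have $\chi(a_1)+\chi(a_2)-\kappa a_1a_2/2=\chi(a_1+a_2)$. Thus \eqref{stop}, \eqref{degree} and \eqref{oneminus} give
\[
\log\frac{M^{a_1,a_2}_\tau}{M^{a_1,a_2}_0}\ge L\sum_j\alpha_j(1-h_j)+\chi(a_1+a_2)\log R-C\sqrt\epsilon\,L .
\]
Only an upper bound on $|Z_1-Z_2|$ is needed here, since its exponent is negative. On \eqref{event} we have $\log(Z_1'(T)/Z_1'(\tau))=-\sigma L-\log R+O(\sqrt\epsilon\,L)$, and so
\[
\log\frac{M^\rho_T(z_1)}{M^\rho_\tau(z_1)}\ge-L\,\Re(A\sigma)-\chi(p-Q)\log R-C\sqrt\epsilon\,L .
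\]
Now $a_1+a_2=p+Q-1$ and $\chi(x)=\chi(2p-1-x)$, so the two terms in $\log R$ cancel. Hence on \eqref{event} the local martingale increases by a factor of at least $\exp\{L(\alpha_1+\alpha_2-f_Q-C\sqrt\epsilon)\}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{block}]
We use the following elementary fact. Suppose that $X=X_0+F+\mathcal M$, where $F$ and $\mathcal M$ are continuous and start at $0$, and $F$ is nonincreasing on every interval on which $X\ge K$. Then
\begin{equation}\label{reflect}
\sup X\le\max(X_0,K)+2\sup|\mathcal M| .
\end{equation}
This follows by looking back to the last time at which $X\le K$.

\emph{The past.} Since $|Z|\ge e^{-N}$, the process $M^\rho$ is a martingale on $[0,s_N]$. Let $\Prob^*$ be $\Prob$ weighted by $M^\rho_{s_N}/M^\rho_0$. By Girsanov's theorem, $dB=dW+\sqrt\kappa\,\Re(\rho/Z)\,ds$, where $W$ is a $\Prob^*$-Brownian motion. Therefore
\[
d\log Z=-\frac{\kappa q}{2}\,\frac{ds}{Z^2}+\frac{\kappa\bar\rho}{2}\,\frac{ds}{|Z|^2}+d\mathcal M,\qquad d\mathcal M=\frac{\sqrt\kappa\,dW}{Z}.
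\]
By \eqref{flow},
\begin{equation}\label{pastid}
\log\frac ZY=\frac{i\pi}2-\frac\kappa4\Big[q\log Z'-(1-\bar q)\log\frac{Y}{Y_0}\Big]+\mathcal M .
\end{equation}
The real and imaginary parts of $\mathcal M$ have quadratic variation at most $\frac\kappa2\log(Y/Y_0)\le CN$. So the event $G=\{\sup|\mathcal M|\le N^{2/3}\}$ has $\Prob^*$-probability at least $1/2$ for large $N$.

The real part of \eqref{pastid} is $X=\log(1/\sin\theta)\ge0$. Its drift is
\[
-\frac\kappa4\big(2Q-1+O(\sin\theta)\big)\,d\log Y,
\]
which is negative when $X$ is large. By \eqref{reflect}, $X=O(N^{2/3})$ on $G$. The last equation of \eqref{flow} then shows that $\log Y$ and $\log|Z|$ are $O(N^{2/3})$ at time $s_N$. At that time \eqref{pastid} gives $\log Z'=(1-\vartheta\sigma)N+O(N^{2/3})$. Thus $G\subset\mathcal A_N(P)$ for large $N$.

By \eqref{degree}, on $G$ we also have $\log(M^\rho_{s_N}/M^\rho_0)=I^-N+O(N^{2/3})$. The first estimate follows from $\Prob[G]=\E^*[M_0^\rho/M_{s_N}^\rho;G]$.

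\emph{The future.} Stop at time $s_N$, or earlier if some $K_j$ reaches $3N\max_j\mu_j$. Up to this time each $\log V_j$ has drift of bounded total variation and a martingale part of bounded quadratic variation, so $V_j$ stays positive. By Novikov's condition, the stopped process $\widehat M$ is a martingale. Let $\Prob^*$ now be $\Prob$ weighted by it. Under $\Prob^*$,
\begin{equation}\label{futureid}
\log\frac{V_j}{v}=\frac{\kappa e_j}{2}K_j-\kappa\beta_{3-j}\int\frac{ds}{V_1V_2}+\mathcal M_j,
\end{equation}
where $\mathcal M_j$ is a martingale with quadratic variation $\kappa K_j/2\le CN$. The middle term is absent if $n=1$. For large $N$, the event $G$ that every $|\mathcal M_j|$ stays below $N^{2/3}$ has $\Prob^*$-probability at least $1/2$.

Let $D=V_1+V_2$ if $n=2$, and $D=(v^2+s)^{1/2}$ if $n=1$. Put $u=\log(D/D_0)$ and $X_j=\log(D/V_j)$. If $n=2$, then $du=2\,ds/(V_1V_2)$ and $1+\kappa\beta_{3-j}/2=\kappa e_j(\mu_j-1)/2$. If $n=1$, then $1=\kappa e_1(\mu_1-1)/2$. In both cases \eqref{futureid} becomes
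\begin{equation}\label{Xj}
X_j=X_j(0)-\frac{\kappa e_j}{2}\big[K_j-(\mu_j-1)u\big]-\mathcal M_j .
\end{equation}

If $n=2$, then $X_j\ge0$ and $dK_j/du=e^{X_j}-1$. So \eqref{reflect} gives $X_j=O(N^{2/3})$ on $G$. Since $d(D^2)=4e^{X_1+X_2}ds$, we get $\log D=\log(v+\sqrt s)+O(N^{2/3})$. If $n=1$, then $dK_1/du=4e^{2X_1}$. Now \eqref{reflect} applies to both $X_1$ and $-X_1$, and we reach the same conclusions.

By \eqref{Xj}, $K_j=(\mu_j-1)u+O(N^{2/3})$ on $G$. For large $N$ this shows that we do not stop before $s_N$, and that \eqref{B} holds. Finally, by \eqref{two}, on $G$ we have
\[
\log\frac{\widehat M_{s_N}}{\widehat M_0}=N\Big[\sum_j\big(\beta_j-h_j(\mu_j-1)\big)+\frac\kappa2\beta_1\beta_2\Big]+O(S)=I^+N+O(S).
\]
The second estimate follows as before.
\end{proof}

\begin{proof}[Proof of Lemma \ref{geometry}]
The only property of $U$ that we use is L\'evy's modulus of continuity. Fix $t\in\T$. Implied constants do not depend on $t$ or $k$. Those in the terms $O(k^{7/4})$ may depend on $U$ and $k_0$.

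\emph{Step 1: the past.} Let $\psi_k=\varphi_{t-\tau_{k_0},t-\tau_k}$, and put
\[
\zeta_k=\psi_k(i\ell_k),\qquad\Lambda_k=\log\big(\ell_k\psi_k'(i\ell_k)\big).
\]
We have $\psi_{k+1}=\psi_k\circ\varphi_{t-\tau_k,t-\tau_{k+1}}$. By \eqref{A} and \eqref{koebe}, with absolute constants,
\[
\Lambda_{k+1}=\Lambda_k-\vartheta_k\sigma_kN_k+O(S_k),\qquad|\zeta_{k+1}-\zeta_k|\le e^{\Re\Lambda_k+O(S_k)}.
\]
Here $\Lambda_{k_0}=\log\ell_{k_0}$. If $k_0$ is large, it follows that $\sum_{k>k_0}|\zeta_{k+1}-\zeta_k|\le\ell_{k_0}e^{-cN_{k_0}}$. This is less than half of $\ell_{k_0}e^{-S_{k_0}}$, and $\ell_{k_0}e^{-S_{k_0}}\le\Im\zeta_{k_0+1}$ by \eqref{A}. So the points $\zeta_k$ stay in a fixed compact convex subset of $\HH$ and converge to a point $\zeta_\infty$. Define
\[
z(t)=\varphi_{t-\tau_{k_0}}(\zeta_\infty).
\]
These points lie in a compact subset of $\HH$. By \eqref{flow}, $\log\varphi'_{t-\tau_{k_0}}$ is bounded on the set that contains the $\zeta_k$. Therefore
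\[
\log\big(\ell_k\varphi_{t-\tau_k}'(i\ell_k)\big)=-\Psi_k+O(k^{7/4}),\qquad|\varphi_{t-\tau_k}(i\ell_k)-z(t)|\le r_ke^{O(k^{7/4})}.
\]

Next run the reverse flow from $i\ell_k$, from time $t+\tau_k$ down to time $t-\tau_k$. By \eqref{flow}, $\ell_k\le Y\le3\ell_k$ and $|\log Z'|\le4$. By L\'evy's modulus, $|\Re Z|\le Ck\ell_k$. So the flow ends within hyperbolic distance $O(\log k)$ of $i\ell_k$. Using \eqref{koebe} again, we find that whenever $\varrho(\zeta,i\ell_k)=O(S_k)$,
\begin{equation}\label{past}
\log\big(\ell_k\varphi_{t+\tau_k}'(\zeta)\big)=-\Psi_k+O(k^{7/4}),\qquad|\varphi_{t+\tau_k}(\zeta)-z(t)|\le r_ke^{O(k^{7/4})}.
\end{equation}

\emph{Step 2: the future.} Call $[t+\tau_{k+1},t+\tau_k]$ the $k$th block. Let $V_j^k$ be the solution of \eqref{bessel} that starts at the beginning of this block from $\ell_{k+1}e^{-2S_k}$. After scaling, it is the solution in \eqref{B}. At the end of the block it lies in $[\frac12\ell_ke^{-S_k},2\ell_ke^{S_k}]$, so it exceeds the initial value of $V_j^{k-1}$.

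Hence $V_j^m$ can be continued through the blocks $m-1,\dots,k_0$, and these continuations increase with $m$. Since differences of solutions do not increase, their values at time $t+\tau_k$ are at most $\sum_{i\ge k}2\ell_ie^{S_i}\le3\ell_ke^{S_k}$. Their limit $V_j$ solves \eqref{bessel} on $(t,t+\tau_{k_0}]$, and
\begin{equation}\label{Vbounds}
V_j(t+\tau_k)\le3\ell_ke^{S_k},\qquad V_j\ge\ell_ke^{-3S_k}\ \text{ on }[t+\tau_k,t+\tau_{k_0}].
\end{equation}
On the $k$th block we also have
\[
V_j^k\le V_j\le V_j^k+3\ell_{k+1}e^{S_{k+1}} .
\]
Once the scaled time in the block exceeds $e^{-2N_k+8S_k}$, the first bound in \eqref{B} gives $V_j^k\ge\ell_{k+1}e^{3S_k}$, and so $V_j/V_j^k\le1+e^{-S_k}$. By the second bound in \eqref{B}, the integral of $2/(V_j^k)^2$ before that time is $O(S_k)$. Thus the integral of $2/V_j^2$ over the block is $(\mu_{j,k}-1)N_k+O(S_k)$.

The time $T$ lies in the block $k_0$. For $k>k_0$ define
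\[
x_j=(-1)^jV_j(T),\qquad J_{j,k}=\int_{t+\tau_k}^T\frac{2}{V_j^2},\qquad y_{j,k}=\ell_k\,e^{-4S_k-J_{j,k}} .
\]
Summing over the blocks gives $J_{j,k}=O(k^2)$ and
\begin{equation}\label{yk}
\log y_{j,k}=-\sum_{k_0\le i<k}\mu_{j,i}N_i+O(k^{7/4}).
\end{equation}

\emph{Step 3: the type of $x_j$.} Let $z\in\overline\HH$ satisfy $|z-x_j|\le2y_{j,k}$, and run the reverse flow $Z(u)=\varphi_{u,T}(z)$ from $u=T$ down to $u=t+\tau_k$. The function $(-1)^jV_j$ is the solution of the same equation started from $x_j$. The difference $\Delta=Z-(-1)^jV_j$ satisfies
\[
\partial_u\Delta=-\frac{2\Delta}{(-1)^jV_j\,Z}.
\]
As long as $|\Delta|\le4\ell_ke^{-4S_k}$, the lower bound in \eqref{Vbounds} gives $Z=(-1)^jV_j\,(1+O(e^{-S_k}))$. It follows that
\[
\Delta(u)=\Delta(T)\exp\Big\{\int_u^T\frac2{V_j^2}+O(k^2e^{-S_k})\Big\}.
\]
For large $k$ this keeps $|\Delta|$ below $3\ell_ke^{-4S_k}$, so the estimate persists down to $u=t+\tau_k$. In the same way, \eqref{flow} gives $\log\varphi_{t+\tau_k,T}'(z)=J_{j,k}+o(1)$.

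Take $z=x_j+iy_{j,k}$. Then $\Delta(t+\tau_k)=i\ell_ke^{-4S_k}(1+o(1))$. By \eqref{Vbounds}, the point $Z(t+\tau_k)$ is within hyperbolic distance $O(S_k)$ of $i\ell_k$, so \eqref{past} applies to it. With $w_{j,k}=\varphi_T(x_j+iy_{j,k})$, the chain rule gives
\begin{equation}\label{final}
\log\big(y_{j,k}\,\varphi_T'(x_j+iy_{j,k})\big)=-\Psi_k+O(k^{7/4}),\qquad|w_{j,k}-z(t)|\le r_ke^{O(k^{7/4})}.
\end{equation}
Since $P_k\to P$, we have $\Psi_k\sim\vartheta\sigma k^2$, and $\log y_{j,k}\sim-\alpha_j\vartheta k^2$ by \eqref{yk}. So \eqref{type} holds along the sequence $y_{j,k}$, with limit $\sigma/\alpha_j$. It holds along all $y$ by \eqref{koebe}, because $\log y_{j,k+1}/\log y_{j,k}\to1$. Also $\varphi_T(x_j)=z(t)$ for each $j$ by \eqref{final}. Hence $z(t)\in\Theta_T(P)$.

\emph{Step 4: the covering.} We now show the dependence on $t$, and we may assume that $k$ is large. Let $t,t'\in\T$ with $t'>t+\tau_k$. By Step 3, the reverse flow from a real point within $2y_{1,k}(t)$ of $x_1(t)$ stays bounded away from $0$ down to time $t+\tau_k$. By \eqref{Vbounds}, the reverse flow from $x_1(t')$ comes arbitrarily close to $0$ as $u\downarrow t'$. Therefore $|x_1(t')-x_1(t)|>2y_{1,k}(t)$. In particular,
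\begin{equation}\label{apart}
\varrho\big(x_1(t)+iy_{1,k}(t),\;x_1(t')+iy_{1,k}(t')\big)>1 .
\end{equation}

Consider the times $t\in\T$ for which $z(t)$ lies in a given disk of radius $r_k$. By \eqref{final} and \eqref{quarter}, the points $w_{1,k}(t)$ lie in a disk of radius $r_ke^{Ck^{7/4}}$, and each is at distance at least $r_ke^{-Ck^{7/4}}$ from $\partial H_T$. Divide this disk into $e^{O(k^{7/4})}$ cells of diameter at most $r_ke^{-Ck^{7/4}}/50$. By \eqref{close} and \eqref{apart}, two times whose points lie in the same cell differ by at most $\tau_k$. This gives the required cover.
\end{proof}

It remains to treat the Brownian frontier.

\begin{proof}[Proof of Corollary \ref{frontier}]
Let $\kappa=8/3$. By invariance of types, the type of a point of $\gamma$ can be computed from a conformal map onto the left or right component of $\HH\setminus\gamma$. It is also preserved by maps that are conformal near the point. So Theorem \ref{main} holds for chordal $SLE_{8/3}$ in any simply connected domain. By reflection symmetry it holds with the two sides interchanged.

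Under the rooted $SLE_\kappa$ loop measure, given the loop up to a nontrivial stopping time before it closes, the remainder is a chordal $SLE_\kappa$ \cite[Theorem 1.1]{Zh21}. Applying this at the exit times of small disks about the root, we obtain (i)--(iii) for almost every rooted loop. The unrooted loop measure is absolutely continuous with respect to the integral of the rooted measures. For $\kappa=8/3$ it is a multiple of the measure on outer boundaries induced by the Brownian loop measure \cite{Zh21,Wer}. The Brownian loop measure is a mixture of translates and dilates of the law of the bridge, and (i)--(iii) are invariant under translations and dilations. So they hold almost surely for the bridge.
\end{proof}

\end{document}
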